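\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newcommand{\F}{\mathbb F}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\OO}{\mathcal O}
\newcommand{\PP}{\mathcal P}
\newcommand{\FF}{\mathcal F}
\newcommand{\mm}{\mathfrak m}
\newcommand{\nn}{\mathfrak n}
\newcommand{\EE}{\mathbb E}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\aug}{aug}
\DeclareMathOperator{\re}{Re}
\numberwithin{equation}{section}
\newtheorem{lem}{Lemma}[section]
\newtheorem{thm}[lem]{Theorem}
\newtheorem{cor}[lem]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[lem]{Remark}

\begin{document}
\title{Uniform non-vanishing for cubic $L$-functions, with a power saving in the genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Fix $q\equiv2\pmod 3$. We show that the proportion of cubic characters of genus $g$ over $\F_q[T]$ with $L(\frac12,\chi)=0$ is $O(g^{-2/3+\varepsilon})$. At an arbitrary point of the critical line, which may depend on $g$, the proportion is $O(g^{-0.42})$. Similar bounds hold for characters of any odd prime power order coprime to $q$, in both the Kummer and the non-Kummer setting. As an application of the uniformity, almost all pairs of such $L$-functions have no common zero on the critical line. The proof is $\ell$-adic: it applies Weyl differencing to a matrix built from the action of Frobenius on the fundamental group of a punctured line.
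\end{abstract}
\maketitle

\section{Introduction}

Chowla's conjecture asserts that Dirichlet $L$-functions do not vanish at $s=1/2$. For quadratic characters, Soundararajan \cite{Sound} obtained the proportion $7/8$ over $\Q$, and Bui and Florea \cite{BF} obtained more than $94\%$ over $\F_q[T]$. Ellenberg, Li and Shusterman \cite{ELS} proved a proportion that tends to $1$ as $q$ grows. Recently Koymans, Pagano and Shusterman \cite{KPS} reached $100\%$ for imaginary quadratic characters and fixed $q\equiv1\pmod 8$. Shen \cite{Shen} extended this to all global function fields of odd characteristic, with an exceptional proportion $O(n^{-1/2000})$ in conductor degree $n$.

For characters of higher order, the results in the literature are much weaker. Let $q\equiv2\pmod3$, and let $\mathcal C(g)$ be the set of primitive cubic Dirichlet characters of genus $g$ over $\F_q[T]$. For odd $q$, David, Florea and Lal\'in \cite{DFL} used mollified moments to show that $L(\frac12,\chi)\ne0$ for a proportion at least $0.4718e^{-e^{182}}$ of $\mathcal C(g)$. Hong \cite{Hong} raised this to $e^{-e^{53}}$. Positive proportions are also known for residue symbols in the Kummer setting \cite{DFL2}, and $14\%$ is known for a cubic family over $\Q(\sqrt{-3})$ \cite{DdFDS}. In the other direction, Donepudi and Li \cite{DL} found infinitely many cubic characters with a central zero over certain fields $\F_q$.

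We replace the positive proportion of \cite{DFL} by density one, with a power saving in $g$, at every point of the critical line.

\begin{thm}\label{cubic}
Let $q\equiv2\pmod3$ and $\varepsilon>0$. Then, as $g\to\infty$,
\[\#\{\chi\in\mathcal C(g):L(\tfrac12,\chi)=0\}\ll g^{-2/3+\varepsilon}\,\#\mathcal C(g).\]
Moreover, uniformly for $\re s=1/2$,
\[\#\{\chi\in\mathcal C(g):L(s,\chi)=0\}\ll g^{-1+1/\sqrt3+\varepsilon}\,\#\mathcal C(g).\]
\end{thm}

We use no moments. The strategy of varying the prime factors of the conductor, and comparing the twists at the vertices of a cube, is due to Smith \cite{Smith}; see also Koymans and Pagano \cite{KP} for odd primes. It was brought to Chowla's conjecture in \cite{KPS}, together with a repeated use of Cauchy--Schwarz for which those authors credit Smith. Differences of cocycles on a common free group are used in \cite{Shen}. We carry out this strategy with Ihara's pro-$\ell$ braids \cite{Ihara}, and our matrix is a version of the Gassner matrix studied in \cite{KMT}. The reciprocity law that we need is an analogue of the symmetry of Milnor's link invariants \cite{Milnor,HL}. In this form the method needs no information on the distribution of a first Selmer group, and it can use nearly all the prime factors of the conductor. This is what gives the exponents and the uniformity in $s$.

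\subsection{Statement of the results}
Let $\ell\nmid q$ be an odd prime and let $r>1$ be a power of $\ell$. Let $\FF_r(n)$ be the set of primitive Dirichlet characters of order $r$ over $\F_q[T]$ with conductor of degree $n$. We take $n$ to be large and divisible by the order of $q$ modulo $\ell$; without this divisibility the set is empty. Let $\theta$ be the index of $\langle q\rangle$ in $(\Z/r\Z)^\times$. Put
\[S=\begin{cases}\ell^2&\text{if $s=1/2$ and $q$ is not a square modulo $\ell$,}\\ \ell&\text{otherwise,}\end{cases}\]
and, for $0<\rho<1$, put
\[\delta(\rho)=\min\{1,\ \theta(1-\rho),\ \log_2(1/\rho)\}.\]

\begin{thm}\label{general}
For every $\varepsilon>0$, uniformly for $\re s=1/2$,
\[\#\{\chi\in\FF_r(n):L(s,\chi)=0\}\ll_{q,r,\varepsilon}n^{-\delta(S^{-1/2})+\varepsilon}\,\#\FF_r(n).\]
\end{thm}

Uniformity in $s$ lets us treat many points at once.

\begin{cor}\label{many}
Let $\delta=\delta(\ell^{-1/2})$.
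\begin{enumerate}
\item[(i)] For all but a proportion $O(n^{-\delta/4+\varepsilon})$ of the pairs $\chi,\chi'\in\FF_r(n)$, the functions $L(s,\chi)$ and $L(s,\chi')$ have no common zero on the critical line.
\item[(ii)] For all but a proportion $O(n^{-\delta/2})$ of the $\chi\in\FF_r(n)$, every zero $s$ of $L(s,\chi)$ on the critical line satisfies $[\Q(q^s):\Q]\gg\sqrt{\log n}$.
\item[(iii)] Fix $s$ with $\re s=1/2$. For all but a proportion $o(1)$ of the $\chi\in\FF_r(n)$, we have $L(s+2\pi it/\log q,\chi)\neq0$ for all $t\in\Q$ simultaneously.
\end{enumerate}
\end{cor}

These results come from an estimate on product sets. A \emph{box} is a subset of $\FF_r(n)$ of the form $\{\chi_0\chi_1\cdots\chi_k\}$. Here $\chi_0$ is fixed, and $\chi_i$ runs over all characters of order $r$ whose conductor is a prime of a given degree $d_i$. We require that $d_1<\dots<d_k$, and that no prime factor of the conductor of $\chi_0$ has one of these degrees. Let $N$ be the number of prime factors of the conductors in the box. We fix an embedding $\overline\Q\subset\overline\Q_\ell$.

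\begin{thm}\label{box}
Let $\re s=1/2$ with $q^s$ algebraic, let $D=[\Q_\ell(\mu_r,q^s):\Q_\ell]$, and let $S^{-1/2}<\rho<1$. Suppose that a box satisfies
\[N\le(\log n)^2,\qquad d_i\ge2^iD(\log n)^7\quad(1\le i\le k).\]
Then the proportion of its characters with $L(s,\chi)=0$ is $O(N^C\rho^k)$. Both $C$ and the implied constant depend only on $q,r,\rho$.
\end{thm}

\begin{rem}
One would like to save a power of $q^n$ in Theorem \ref{general}, and we do not achieve this. The method gives nothing for prime conductors, which form a proportion $\asymp1/g$ of $\mathcal C(g)$. It also does not cover even orders, or orders with two distinct prime factors.
\end{rem}

\subsection{Proof of Theorem \ref{cubic}}
When $q\equiv2\pmod3$, cubic characters are unramified at infinity, so $\mathcal C(g)=\FF_3(g+2)$ by Riemann--Hurwitz. We have $\theta=1$, and $q$ is not a square modulo $3$. Now apply Theorem \ref{general}, noting that $\delta(1/3)=2/3$ and $\delta(1/\sqrt3)=1-1/\sqrt3$.\qed

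\subsection{Overview of the paper}
Section \ref{background} describes the fundamental group and interprets a zero as an affine action. In Section \ref{setting} we attach to each character a matrix whose corank is at least $2$ when the $L$-value vanishes, and we deduce Theorem \ref{box} from three lemmas. The first says that every second $\ell$-adic digit of the matrix is equidistributed in certain directions; it is proved in Section \ref{technical}. The other two show that these directions suffice to lower the corank; they are proved in Section \ref{algebra}. In Section \ref{counting} we partition the family into boxes and prove Theorem \ref{general} and Corollary \ref{many}.

\section{Background}\label{background}

Let $\PP_d$ be the set of primes (monic irreducibles) of degree $d$, so that $\#\PP_d=q^d/d+O(q^{d/2}/d)$. Fix a primitive $r$th root of unity $\zeta$, put $\lambda=\zeta-1$, and normalize the $\ell$-adic valuation by $\ord\lambda=1$. The valuation of a vector is the least valuation of its coordinates. We write $[h,h']=hh'h^{-1}h'^{-1}$.

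A primitive character $\chi\neq1$ with $\chi^r=1$ has square-free conductor $F$. We have $L(s,\chi)=\mathcal L(q^{-s},\chi)$, where $\mathcal L(X,\chi)=\sum_{f\text{ monic}}\chi(f)X^{\deg f}$ is a polynomial of degree $\deg F-1$. Since $\chi(f)\equiv1\pmod\lambda$ whenever $(f,F)=1$,
\begin{equation}\label{congruence}
(1-qX)\mathcal L(X,\chi)\equiv\prod_{P\mid F}(1-X^{\deg P})\pmod\lambda.
\end{equation}
We may therefore assume throughout that $q^s$ is algebraic and an $\ell$-adic unit. Let $E=\Q_\ell(\zeta,q^s)$, with ring of integers $\OO$ and maximal ideal $\mm$. Then $\OO/\lambda$ is an $\F_\ell$-algebra with at most $\ell^D$ elements.

\subsection{Markings}
Let $Z\subset\overline\F_q$ be the set of roots of finitely many primes, listed in order of non-decreasing degree. Let $\Omega_Z$ be the maximal pro-$\ell$ extension of $\overline\F_q(T)$ unramified outside $Z\cup\{\infty\}$, and let $\pi_Z$ be its Galois group over $\overline\F_q(T)$. Once a generator of $\Z_\ell(1)$ is fixed, a place $\tilde\alpha$ of $\Omega_Z$ above $\alpha\in Z$ determines a generator $x_\alpha$ of its inertia group. By Grothendieck \cite[XIII, 2.12]{SGA}, these choices can be made so that $\pi_Z$ is the free pro-$\ell$ group on the $x_\alpha$, and the ordered product $z=\prod x_\alpha$ generates the inertia group of a place above $\infty$. Fix $z$, and fix an arithmetic Frobenius $\Phi\in\mathrm{Gal}(\Omega_Z/\F_q(T))$ at that place. Then $\Phi z\Phi^{-1}=z^q$.

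A \emph{marking} consists of places $\tilde\alpha$ with $\prod x_\alpha=z$, together with a first root $\alpha_1=\alpha_1(P)$ of each prime $P$. We put $\alpha_{j+1}=\alpha_j^q$. Let $y_\alpha\in\pi_Z$ be the unique element such that $y_\alpha\Phi$ sends $\tilde\alpha$ to the chosen place above $\alpha^q$, and in which $x_{\alpha^q}$ has exponent sum zero. Then
\begin{equation}\label{braid}
X_\alpha:=\Phi x_\alpha\Phi^{-1}=y_\alpha^{-1}x_{\alpha^q}^{\,q}\,y_\alpha,\qquad\prod_{\alpha\in Z}X_\alpha=z^q.
\end{equation}
If $Z'\subset Z$ is the set of roots of some of the primes, then $\pi_{Z'}$ is obtained by killing the $x_\alpha$ with $\alpha\notin Z'$. A marking restricts to $Z'$, compatibly with the elements $x_\alpha$ and $y_\alpha$.

For $\gamma<\gamma'$ in $Z$, consider the following pure braid move. Apply $x_\gamma x_{\gamma'}$ to $\tilde\gamma$ and $\tilde\gamma'$, and apply $[x_\gamma,x_{\gamma'}]$ to the places strictly between them. This preserves $\prod x_\alpha$. The moves induce bijections modulo every open normal subgroup of $\pi_Z$, so they generate a profinite group. A \emph{random marking} is obtained by applying a Haar-random element of this group to the initial places, and choosing the first roots uniformly and independently.

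\begin{lem}\label{cheb}
Suppose that $Z$ contains all points of degree $d$, and that $Z'\subset Z$ contains none. Choose a random marking and, independently, a uniform $Q\in\PP_d$. Let $\beta_j=\alpha_j(Q)$, and let $g_j$ be the image of $y_{\beta_j}$ in $\pi_{Z'}$. Condition on the restriction of the marking to $Z'$ and on $g_1,\dots,g_{d-1}$. If $f$ is a function of mean zero on a finite quotient $\Gamma$ of $\pi_{Z'}$, with $|f|\le1$, then
\[\EE f(g_d)\ll\#\Gamma\,(\#Z'+1)\,q^{-d/2}.\]
\end{lem}

\begin{proof}
Let $\tilde\beta_j'$ be the place of $\Omega_{Z'}$ below $\tilde\beta_j$. For $\alpha\in Z'$, the move attached to $\alpha$ and $\beta_j$ applies $x_\alpha$ to $\tilde\beta'_j$. It changes neither the restricted marking nor the other $\tilde\beta'_i$. Hence, given $\beta_1$ and the restricted marking, the $\tilde\beta'_j$ are independent and uniform. So $g_1,\dots,g_{d-1}$ are independent of $(\beta_1,\tilde\beta_1')$. With $h=\Phi g_{d-1}\Phi\cdots g_1\Phi$, it follows that $\sigma=g_dh$ is the Frobenius at a uniform place above a uniform point of degree $d$.

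Write $f(g)=\sum_\psi\dim\psi\,\tr(A_\psi\psi(g))$, where $\psi$ runs over the non-trivial irreducible unitary representations of $\Gamma$ and $\|A_\psi\|\le1$. Moving $\tilde\beta_1'$ by $x\in\pi_{Z'}$ replaces $g_d$ by $xg_dhx^{-1}h^{-1}$. By Schur's lemma, the average of $\psi(g_d)$ over $x$ is zero unless $\psi$ is isomorphic to its conjugate by $h$. In that case $\psi$ extends, with finite image, to $\pi_{Z'}\rtimes\overline{\langle h\rangle}=\mathrm{Gal}(\Omega_{Z'}/\F_{q^d}(T))$, and the average is $\tr\psi(\sigma)\,\psi(h)^{-1}/\dim\psi$.

This extension is tame, and geometrically irreducible and non-trivial. By Weil's theorem, the sum of its Frobenius traces over $\F_{q^d}\setminus Z'$ is $O(\#Z'\dim\psi\;q^{d/2})$. Only $O(q^{d/2})$ of these points have degree less than $d$. So $\psi$ contributes $O((\dim\psi)^2(\#Z'+1)q^{-d/2})$, and we sum over $\psi$.
\end{proof}

\subsection{Zeros and affine actions}
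By class field theory, we view a character whose conductor $F$ has its roots in $Z$ as a character of $\mathrm{Gal}(\Omega_Z/\F_q(T))$. Put $t_\alpha=\chi(x_\alpha)$, so that $t_\alpha=t_{\alpha^q}^{\,q}$. The component of $\chi$ at $P$ is determined by $t_{\alpha_1(P)}$, and has the same order.

\begin{lem}\label{affine}
Suppose that $\chi\in\FF_r(n)$, $\re s=1/2$ and $L(s,\chi)=0$. Then there are $u\in\mu_rq^{1-s}$, $\tau\in E$, and a continuous action $h\cdot v=\chi(h)v+c(h)$ of $\pi_Z$ on $E$ with no global fixed point, such that $x_\alpha$ acts trivially when $F(\alpha)\ne0$, and
\begin{equation}\label{equivariant}
(\Phi h\Phi^{-1})\cdot(uv+\tau)=u(h\cdot v)+\tau\qquad(h\in\pi_Z,\ v\in E).
\end{equation}
\end{lem}

\begin{proof}
Let $U$ be the complement of the roots of $F$ in the affine line over $\overline\F_q$. By the trace formula, $q^s$ is an eigenvalue of geometric Frobenius on $H^1_c(U,E(\overline\chi))$. By Poincar\'e duality, $q^{s-1}$ is an eigenvalue of $\Phi$ on $H^1(U,E(\chi))$. Let $c$ be a cocycle representing an eigenvector. It defines an affine action with pro-$\ell$ image, and there is no fixed point because $c$ is not a coboundary. With $u=\chi(\Phi)q^{1-s}$, the eigenvalue equation reads $c(\Phi h\Phi^{-1})=uc(h)+(1-\chi(h))\tau$ for some $\tau$. This is \eqref{equivariant}.
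\end{proof}

\section{Setting and proof of Theorem \ref{box}}\label{setting}

\subsection{Setting}
We may assume that $k$, and hence $n$, is large. Put $Y=D(\log n)^7$. Let $Z$ consist of the roots of the conductor of $\chi_0$ and all points of degrees $d_1,\dots,d_k$, and choose a random marking. For any marking, $\chi_i$ corresponds to a pair $(P_i,\zeta_i)$, where $P_i\in\PP_{d_i}$ is its conductor and $\zeta_i=t_{\alpha_1(P_i)}$ is a primitive $r$th root of unity.

Fix $\zeta_1,\dots,\zeta_k$ and $u\in\mu_rq^{1-s}$. It is enough to bound the probability, over the marking and independent uniform primes $P_i$, that an action as in Lemma \ref{affine} exists with this $u$.

The number $t=\chi(z)$ is now constant, and $t^q=t$. Taking $h=z$ in \eqref{equivariant} gives $(u-q)c(z)=0$ if $t=1$, and $(u-1)c(z)+(1-t)\tau=0$ if $t\ne1$. Since $u\neq q$, in both cases we obtain a relation
\begin{equation}\label{infinity}
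Ac(z)+B\tau=0,
\end{equation}
where $A,B\in\OO$ are constants and at least one of them is a unit.

\subsection{The matrix}
Let $V\subset\{1,\dots,k\}$ with $\#V\ge k-8$. We call the primes $P_i$ with $i\in V$ \emph{moving}, and the other prime factors of the conductor \emph{fixed}. Column and row vectors of length $N+1$ are written
\[a=\big(\tau,(p_i)_{i\in V},(a_P)_{P\text{ fixed}}\big),\qquad b=\big(b_\infty,(b_i)_{i\in V},(b_P)_{P\text{ fixed}}\big).\]

Given $a$, we define an action $h\cdot v=\chi(h)v+c(h)$ and points $p_\alpha$. The generators away from the conductor act trivially. For a prime $P$ of the conductor, with roots $\alpha_1,\dots,\alpha_d$, put $p_{\alpha_1}=p_i$ if $P=P_i$ is moving, and $p_{\alpha_1}=0$ if $P$ is fixed. We require
\begin{align}
p_{\alpha_{j+1}}&=y_{\alpha_j}\cdot(up_{\alpha_j}+\tau)&&(1\le j<d),\label{sys1}\\
c(x_{\alpha_j})&=(1-t_{\alpha_j})p_{\alpha_j}+u^{j-1}\frac{1-t_{\alpha_j}}{1-t_{\alpha_1}}\,\chi(y_{\alpha_{j-1}}\cdots y_{\alpha_1})\,a_P&&(1\le j\le d),\label{sys2}
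\end{align}
where the last term is omitted if $P$ is moving. Since $\pi_Z$ is free, any values $c(x_\alpha)$ define an action. They then give points by \eqref{sys1}, and new values by \eqref{sys2}. This map on values is affine, with linear part divisible by $\lambda$. So the system has a unique solution, which is linear in $a$ with coefficients in $\OO$.

Put $\Delta_P=y_{\alpha_d}\cdot(up_{\alpha_d}+\tau)-p_{\alpha_1}$, and define a square matrix $M^\circ$ over $\OO$ by
\begin{equation}\label{matrix}
bM^\circ a=b_\infty(Ac(z)+B\tau)+\sum_{i\in V}b_i\,\lambda\Delta_{P_i}+\sum_{P\text{ fixed}}b_P\Delta_P.
\end{equation}
With $y_P=y_{\alpha_d}\cdots y_{\alpha_1}$, define $M$ over $E$ by
\begin{equation}\label{diagonal}
bMa=bM^\circ a+\sum_{P\text{ fixed}}\frac{u^{\deg P}\chi(y_P)-1}{1-t_{\alpha_1(P)}}\,b_Pa_P.
\end{equation}

Suppose that we have an action as in Lemma \ref{affine}. For a root $\alpha$ of the conductor, let $v_\alpha$ be the unique fixed point of $x_\alpha$. By \eqref{braid} and \eqref{equivariant}, $v_{\alpha^q}=y_\alpha\cdot(uv_\alpha+\tau)$. Put
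\begin{equation}\label{aV}
a^V=\big(\tau,\ (v_{\alpha_1(P_i)})_{i\in V},\ ((1-t_{\alpha_1(P)})v_{\alpha_1(P)})_{P\text{ fixed}}\big).
\end{equation}
The given action solves \eqref{sys1}--\eqref{sys2} for $a^V$. Indeed, we take $p_\alpha=v_\alpha$ at the moving primes, and $p_{\alpha_j}=v_{\alpha_j}-u^{j-1}\chi(y_{\alpha_{j-1}}\cdots y_{\alpha_1})v_{\alpha_1}$ at the fixed ones. The relations $v_{\alpha_1}=y_{\alpha_d}\cdot(uv_{\alpha_d}+\tau)$ and \eqref{infinity} then say that $Ma^V=0$.

The same computation applies to $c=1-\chi$ and $\tau=1-u$, for which every $v_\alpha$ is $1$. It gives a kernel vector $a_0^V$. This is independent of $a^V$, because our action has no global fixed point. So a zero forces $M$ to have corank at least $2$.

\subsection{The space $W$}\label{ends}
We now define the directions in which the digits of $M$ are equidistributed. All linear forms in this subsection have coefficients in $\OO/\lambda$. Let $\lk(\alpha,\gamma)\in\F_\ell$ be the exponent sum of $x_\alpha$ in $y_\gamma$. For a root $\gamma=\alpha_j(P)$ of a fixed prime, put
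\[a_\gamma=(u/q)^{j-1}a_P,\qquad b_\gamma=u^{\deg P-j}b_P.\]
Sums over $\gamma$ below run over these roots. For a root $\alpha$ of a moving prime, let $e_\alpha\in\F_\ell^\times$ be the reduction of $(t_\alpha-1)/\lambda$, so that $e_\alpha=qe_{\alpha^q}$. For $i\in V$, with $\alpha_j=\alpha_j(P_i)$ and $d=d_i$, define
\begin{equation}\label{forms}
\begin{aligned}
\xi_{i,1}&=up_i+\tau,&\qquad\xi_{i,j+1}&=u\xi_{i,j}+\tau+u\sum_\gamma\lk(\gamma,\alpha_j)a_\gamma,\\
\eta_{i,d}&=b_i/e_{\alpha_d},&q\eta_{i,j}&=u\eta_{i,j+1}-Ab_\infty-\sum_\gamma\lk(\alpha_{j+1},\gamma)b_\gamma,
\end{aligned}
\end{equation}
and put $\xi'_{i,j}=\eta_{i,j}-\sum_{\gamma<\alpha_j}b_\gamma$.

The \emph{type} of $P_i$ consists of the forms $\xi_{i,j},\xi'_{i,j}$ for $j\le3$, and the values $\chi_i(y_P)$ for $P$ fixed. It depends only on $P_i$, the fixed primes, and the restriction of the marking to their roots. There are $\exp(O(DN))$ possible types. Given the marking and the fixed primes, the types determine $M-M^\circ$.

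An \emph{end} is one of the following pairs $(\xi(a),\xi'(b))$ of linear forms.
\begin{itemize}
\item The pair $(qa_{\gamma^q},b_\gamma)$, for a root $\gamma$ of a fixed prime. Its \emph{support} is empty.
\item The pair $(\xi_{i,j}-\xi_{i',j'},\ \xi'_{i,j}-\xi'_{i',j'})$, for $i\ne i'$ in $V$ and $j,j'\le3$. Its support is $\{i,i'\}$.
\end{itemize}
An end is \emph{basic} if it is of the first kind or if $j,j'\le2$. Two ends with disjoint supports define a matrix $w$ of rank at most $2$ by
\begin{equation}\label{generator}
bwa=\xi_1(a)\xi_2'(b)+\xi_2(a)\xi_1'(b).
\end{equation}
In particular, an end of the first kind may be paired with itself. We call these matrices \emph{generators}, and let $W$ be their $\F_\ell$-span. It depends only on the list of types.

\subsection{Proof of Theorem \ref{box}}
We use the following three lemmas.

\begin{lem}\label{equi}
Fix $V$, the fixed primes, and a list $\mathbf t$ of types. Let $m$ be even, with $6\le m\le\#V$. Let $\Psi$ be an additive character of the matrices over $\OO/\lambda^{m+1}$ that is non-trivial on $\lambda^mW$. Then
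\[\EE_{\mathrm{marking}}\Big|\EE_{(P_i)_{i\in V}}\mathbf 1_{\mathrm{types}=\mathbf t}\,\Psi(M^\circ)\Big|\le q^{-Y/20}.\]
\end{lem}

\begin{lem}\label{nondeg}
Suppose that an action as in Lemma \ref{affine} exists. Then for some $V$ with $\#V\ge k-8$ there are $a,b\in\OO^{N+1}$ such that $Ma=0$, $bM=0$, and $bWa\subset\OO/\lambda$ has at least $S$ elements.
\end{lem}

Let $\kappa_m(M)$ be the number of elementary divisors of $M$ of valuation at least $m$, including those equal to zero. We say that $M$ \emph{stalls at $m$} if $\kappa_{m+1}(M)>\frac{29}{30}\kappa_{m-1}(M)$ and there are $a,b\in\OO^{N+1}$ with
\[Ma\equiv0,\quad bM\equiv0\pmod{\lambda^{m+1}},\qquad\#(bWa)\ge S.\]
This depends only on $W$ and on $M$ modulo $\lambda^{m+1}\OO$.

\begin{lem}\label{step}
For any matrix $M$, the proportion of $w\in W$ for which $M+\lambda^mw$ stalls at $m$ is at most $1/S$.
\end{lem}

\begin{proof}[Proof of Theorem \ref{box}]
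Call the even integers in $[6,k-8]$ \emph{levels}. Suppose that the action exists, and take $V$ from Lemma \ref{nondeg}. The sequence $\kappa_m(M)$ is non-increasing and lies between $2$ and $N+1$. Hence $M$ stalls at all but at most $h$ levels, where $h=O(\log N)$.

Now fix $V$ and the fixed primes, and let $m$ be a level. There are $\exp(O(DN^3))$ pairs $(\mathbf t,\Psi)$, and $N^3\le(\log n)^6$. Consider the joint law of the types and of $M^\circ$ modulo $\lambda^{m+1}$. By Lemma \ref{equi} and Fourier inversion, adding a uniform element of $\lambda^mW$ changes this law by $O(q^{-Y/40})$ in total variation, on average over the marking. Such an addition does not affect stalling at the lower levels. By Lemma \ref{step} and induction, the probability that $M$ stalls at each of $j$ given levels is therefore at most
\[S^{-j}+O(kq^{-Y/40})\ll S^{-j}.\]
Summing over $V$ and over the set of exceptional levels, we get the bound
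\[\ll k^8S^{-k/2+h}\sum_{i\le h}\binom ki\le k^8S^{-k/2}(S/x)^h(1+x)^k\qquad(0<x<1).\]
Choosing $x$ with $(1+x)S^{-1/2}\le\rho$ completes the proof.
\end{proof}

\section{The equidistribution lemma}\label{technical}

In this section we prove Lemma \ref{equi}. Choose a generator $w$ with $\Psi(\lambda^mw)\ne1$, and let $J_1,J_2$ be the supports of its two ends. Choose $m$ elements of $V$ that include $J_1\cup J_2$. Let $i_0$ be the largest of them outside $J_1\cup J_2$, and let $I=\{i_1<\dots<i_{m-1}\}$ consist of the others. Write $Q=P_{i_0}$ and $d=d_{i_0}$. Then $d\ge2^{m-4}Y$ and $d_{i_j}\ge2^jY$. We condition on all the primes $P_i$ with $i\notin I\cup\{i_0\}$.

\subsection{Differencing}
Let $f$ be $\Psi(M^\circ)$ times the indicator that $P_i$ has the prescribed type for every $i\in I$. By the triangle inequality, it suffices to bound $T_0=\EE|\EE_{P_{i_1}}f|$, where the outer average includes the marking.

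For $j\ge1$, take independent copies $P_i^0,P_i^1$ of $P_i$ for $i=i_1,\dots,i_j$. Multiply the $2^j$ resulting values of $f$, conjugating them according to parity. Let $T_j$ be the average of this product times the indicator that $P_i^0\ne P_i^1$ for all these $i$. Cauchy--Schwarz gives $|T_{j-1}|^2\le|T_j|+1/\#\PP_{d_{i_j}}$, and so
\[T_0\le mq^{-Y/2}+|T_{m-1}|^{1/2^{m-1}}.\]

Fix pairs $P_i^0\ne P_i^1$ for $i\in I$. Let $Z'$ be the set of roots of all the primes now present except $Q$, and put $\pi'=\pi_{Z'}$. Then $\#Z'\le2n$, and $Z'$ has no point of degree $d$. As in Lemma \ref{cheb}, condition on the restriction of the marking to $Z'$ and on $g_1,\dots,g_{d-1}$. A quantity determined by these data will be called \emph{constant}. The type indicators are constant. Let $\nabla M^\circ$ be the alternating sum of $M^\circ$ over the $2^{m-1}$ choices of primes. We will prove that
\begin{equation}\label{goal}
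\EE\,\Psi(\nabla M^\circ)\ll\exp(O(2^mDN^2))\,nq^{-d/2}.
\end{equation}
This gives $|T_{m-1}|^{1/2^{m-1}}\ll\exp(O(DN^2))\,nq^{-Y/16}$, from which the lemma follows.

\subsection{A single system for the cube}
Let
\[\mathcal A=\OO[\epsilon_i:i\in I\cup\{i_0\}]/(\epsilon_i^2-\lambda\epsilon_i),\qquad\epsilon=\epsilon_{i_0},\qquad\epsilon_J=\prod_{i\in J}\epsilon_i.\]
Put $P^1_{i_0}=Q$. Replace $t_\alpha$ by $1+(t_\alpha-1)\epsilon_i/\lambda$ at the roots of $P_i^1$, and by $1+(t_\alpha-1)(\lambda-\epsilon_i)/\lambda$ at the roots of $P_i^0$. This defines a character with values in $\mathcal A^\times$, which we still call $\chi$.

Solve \eqref{sys1}--\eqref{sys2} over $\mathcal A$ for all these primes together, starting both $P_i^0$ and $P_i^1$ at $p_i$. There is a unique solution as before, since every $1-t_\alpha$ lies in the maximal ideal of $\mathcal A$. In \eqref{matrix}, replace $\lambda\Delta_{P_i}$ by $\epsilon_i\Delta_{P_i^1}+(\lambda-\epsilon_i)\Delta_{P_i^0}$ for $i\in I$, and replace $\lambda\Delta_Q$ by $\epsilon\Delta_Q$.

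We obtain a matrix over $\mathcal A$. Setting $\epsilon=\lambda$ and $\epsilon_i\in\{0,\lambda\}$ recovers $M^\circ$ at the vertices of the cube, while setting $\epsilon=0$ gives a constant matrix. We have
\[\mathcal A/\lambda=R[\epsilon]/(\epsilon^2),\qquad R=(\OO/\lambda)[\epsilon_i:i\in I]/(\epsilon_i^2).\]
Let $M_\epsilon$ be the coefficient of $\epsilon$ in our matrix modulo $\lambda$. It is a matrix over $R$, and
\begin{equation}\label{top}
\nabla M^\circ\equiv\text{constant}+\lambda^m\cdot(\text{coefficient of $\epsilon_I$ in }M_\epsilon)\pmod{\lambda^{m+1}}.
\end{equation}
For the rest of the section we work modulo $\lambda$, and we treat the coordinates of $a$ and $b$ as variables.

\subsection{The dependence on $Q$}
Let $\Lambda=\F_\ell[[\pi']]$, with augmentation map $\aug$. We extend $\chi$ and the maps $h\mapsto h\cdot v$, taken at $\epsilon=0$, linearly from $\pi'$ to $\Lambda$.

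Map the free group on the roots of all our primes to $\Lambda^d\rtimes\pi'$, sending $x_\alpha$ to itself for $\alpha\in Z'$, and $x_{\beta_j}$ to the $j$th basis vector $\mathbf e_j$. Since $\epsilon^2=0$, the action on $R[\epsilon]$ factors through this map. For $h\in\pi'$, the vector $h\mathbf e_j$ acts by
\[v\longmapsto v+\epsilon\,e_{\beta_j}(v-h\cdot p_{\beta_j}).\]
The $e_{\beta_j}$ are constant, and so are the $p_{\beta_j}$ modulo $\epsilon$, since \eqref{sys1} does not involve $y_{\beta_d}$.

For $\alpha\in Z'$, write the image of $y_\alpha$ as $y_\alpha'n_\alpha$, with $y'_\alpha\in\pi'$ constant and $n_\alpha\in\Lambda^d$. Let $X_{<\alpha}$ and $X_{<Q}$ be the ordered products, in $\pi'$, of the $X_{\alpha'}$ with $\alpha'$ preceding $\alpha$ and the roots of $Q$, respectively. These are constant. The $\Lambda^d$-component of the product relation in \eqref{braid} is
\[\sum_{\alpha\in Z'}X_{<\alpha}(X_\alpha-1)n_\alpha+qX_{<Q}\sum_{j=1}^dg_j^{-1}\mathbf e_{j+1}=\text{constant},\]
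where $\mathbf e_{d+1}=\mathbf e_1$.

Put $U_\alpha=X_{<Q}^{-1}X_{<\alpha}$. The $X_\alpha$ freely generate $\pi'$, so $\Lambda$ is the ring of non-commutative power series in the $X_\alpha-1$. The elements $U_\alpha(X_\alpha-1)$ have the same linear terms, and hence form a basis of the augmentation ideal as a right $\Lambda$-module. Define $\partial_\alpha h\in\Lambda$ by
\[h-1=\sum_\alpha U_\alpha(X_\alpha-1)\,\partial_\alpha h,\qquad\text{so that}\qquad\partial_\alpha(hh')=(\partial_\alpha h)h'+\partial_\alpha h'.\]
With $g=g_d^{-1}$, we obtain the reciprocity law
\begin{equation}\label{reciprocity}
n_\alpha=\text{constant}-q(\partial_\alpha g)\mathbf e_1.
\end{equation}
With $p=p_{\beta_1}$, its non-constant part acts by $v\mapsto v+\epsilon qe_{\beta_1}\big((\partial_\alpha g)\cdot p-\aug(\partial_\alpha g)v\big)$.

For $\alpha\in Z'$, define a linear form $\tilde b_\alpha$ in $b$, with coefficients in $R$, as follows. Take the system at $\epsilon=0$, replace $\tau$ by $\tau+v$ in the single expression $y_\alpha\cdot(up_\alpha+\tau)$, and solve again. Then the form \eqref{matrix} changes by $v\tilde b_\alpha$. For $h\in\pi'$, put
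\[c'(h)=\sum_\alpha\tilde b_\alpha\,\chi(\partial_\alpha h),\qquad H(h)=\sum_\alpha\tilde b_\alpha\,\big((\partial_\alpha h)\cdot p\big).\]
The product rule for $\partial_\alpha$ gives
\begin{equation}\label{rules}
c'(hh')=c'(h)\chi(h')+c'(h'),\qquad H(hh')=H(h)+H(h')+c'(h)(h'\cdot p-p).
\end{equation}

The $\epsilon$-parts of \eqref{sys1}--\eqref{sys2} on $Z'$ form the same linear system as at $\epsilon=0$, with inhomogeneous terms that are linear in the actions of the $n_\alpha$. By \eqref{reciprocity}, it follows that $M_\epsilon=M_\epsilon(g)$, where
\begin{equation}\label{Meps}
bM_\epsilon(g)a=\text{constant}+qe_{\beta_1}H(g)+K(g)+b_{i_0}\,g^{-1}\cdot(up_{\beta_d}+\tau).
\end{equation}
Here $K(g)=\sum_\alpha\aug(\partial_\alpha g)K_\alpha$ for some constant bilinear forms $K_\alpha$, so $K$ is a homomorphism. The last term comes from $\Delta_Q$.

By \eqref{rules}, the value of the tuple $(\chi,c,c',H,K)$ at $hh'$ is determined by its values at $h$ and $h'$. The tuple therefore defines a finite quotient $\Gamma$ of $\pi'$ through which $M_\epsilon$ factors, and
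\begin{equation}\label{Gamma}
\#\Gamma\le(\#R)^{O(N^2)}=\exp(O(2^mDN^2)).
\end{equation}

Suppose that $h_1,h_2\in\pi'$ satisfy $\chi(h_1)=\chi(h_2)=1$ in $R$. They act on $R$ by translations, so $[h_1,h_2]$ acts trivially. It is also killed by $c'$ and $K$. Comparing $H(h_1h_2)$ with $H(h_2h_1)$, we deduce from \eqref{rules} and \eqref{Meps} that
\begin{equation}\label{shift}
b\big(M_\epsilon(g[h_1,h_2])-M_\epsilon(g)\big)a=qe_{\beta_1}\big(c'(h_1)c(h_2)-c'(h_2)c(h_1)\big).
\end{equation}

\subsection{Realizing the ends}
Let $\nn\subset R$ be the ideal generated by the $\epsilon_i$. We claim that, for each end $(\xi,\xi')$ with support $J\subset I$, there is $h\in\pi'$ with $\chi(h)=1$ and
\begin{equation}\label{realize}
(c(h),c'(h))\equiv e\,\epsilon_J\,(\xi,\xi')\pmod{\epsilon_J\nn},\qquad e\in\F_\ell^\times.
\end{equation}

The identity $X_\alpha-1=U_\alpha(X_\alpha-1)+(U_\alpha^{-1}-1)U_\alpha(X_\alpha-1)$ gives
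\begin{equation}\label{cprime}
c'(X_\alpha)=\tilde b_\alpha-c'(U_\alpha)(\chi(X_\alpha)-1).
\end{equation}
Let $\gamma$ be a root of a fixed prime. Then $t_\gamma=1$ in $R$, so the points $p_\gamma$ do not affect $c$. Hence $c(x_\gamma)\equiv a_\gamma$ and $\tilde b_\gamma\equiv b_\gamma$ modulo $\nn$. So $h=X_\gamma$ realizes the end $(qa_{\gamma^q},b_\gamma)$. For the roots $\alpha$ of the moving primes, both $c(x_\alpha)$ and $\tilde b_\alpha$ lie in $\nn$. In particular, $c'(X_{<\alpha})\equiv\sum_{\gamma<\alpha}b_\gamma\pmod\nn$.

Now let $i\in I$ and $\alpha_j=\alpha_j(P_i^1)$, so that $\chi(X_{\alpha_j})=1+e_{\alpha_j}\epsilon_i$. We have $\tilde b_{\alpha_{d_i}}\equiv\epsilon_ib_i\pmod{\epsilon_i\nn}$. For $j<d_i$, a change by $v$ at $\alpha_j$ moves $p_{\alpha_{j+1}}$ by $v$ modulo $\nn$. This passes a change $uv$ to the next step, and it changes $c(x_{\alpha_{j+1}})$ by $-e_{\alpha_{j+1}}\epsilon_iv$. The latter affects $c(z)$ and the $c(y_\gamma)$ through their exponent sums. Thus
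\[\tilde b_{\alpha_j}\equiv u\tilde b_{\alpha_{j+1}}-e_{\alpha_{j+1}}\epsilon_i\Big(Ab_\infty+\sum_\gamma\lk(\alpha_{j+1},\gamma)b_\gamma\Big)\pmod{\epsilon_i\nn}.\]
Comparing with \eqref{forms}, we find that $\tilde b_{\alpha_j}\equiv e_{\alpha_j}\epsilon_i\eta_{i,j}\pmod{\epsilon_i\nn}$. Also, for $j<d_i$ the element $X_{\alpha_j}$ fixes the point $up_{\alpha_j}+\tau$, which is $\xi_{i,j}$ modulo $\nn$. With \eqref{cprime}, this yields
\[c(X_{\alpha_j})\equiv-e_{\alpha_j}\epsilon_i\xi_{i,j},\qquad c'(X_{\alpha_j})\equiv e_{\alpha_j}\epsilon_i\big(\xi'_{i,j}+c'(X_{<Q})\big)\pmod{\epsilon_i\nn}.\]
For all $h,h'\in\pi'$ we have
\begin{equation}\label{commutator}
\begin{aligned}
c([h,h'])&=(\chi(h)-1)c(h')-(\chi(h')-1)c(h),\\
\chi(hh')\,c'([h,h'])&=(\chi(h')-1)c'(h)-(\chi(h)-1)c'(h').
\end{aligned}
\end{equation}
Hence $[X_{\alpha_j(P_i^1)},X_{\alpha_{j'}(P_{i'}^1)}]$ realizes the end $(\xi_{i,j}-\xi_{i',j'},\,\xi'_{i,j}-\xi'_{i',j'})$. This proves \eqref{realize}.

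Let $h_1,h_2$ realize the two ends of $w$. For each $i\in I\setminus(J_1\cup J_2)$ in turn, replace $h_1$ by $[x_\alpha,h_1]$, where $\alpha$ is a root of $P_i^1$. By \eqref{commutator}, this multiplies $c(h_1)$ by $e_\alpha\epsilon_i$ and $c'(h_1)$ by $-e_\alpha\epsilon_i$. The number of such $i$ is odd, because $m$ is even. Since $\epsilon_I\nn=0$, the right-hand side of \eqref{shift} becomes
\[e\,\epsilon_I\,(\xi_1\xi_2'+\xi_2\xi_1')=e\,\epsilon_I\,bwa,\qquad e\in\F_\ell^\times.\]

By \eqref{top}, $\Psi(\nabla M^\circ)$ is thus a function of $g\in\Gamma$ which is multiplied by $\Psi(\lambda^mw)^e\ne1$ under a certain right translation. So it has mean zero. Lemma \ref{cheb} and \eqref{Gamma} now give \eqref{goal}, and Lemma \ref{equi} is proved.\qed

\section{Lowering the corank}\label{algebra}

\subsection{Proof of Lemma \ref{nondeg}}
Call $a\in\OO^{N+1}$ \emph{spread} if, for every $J\subset V$ with $\#J\le4$, some basic end with support disjoint from $J$ has $\ord\xi(a)<1/2$.

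Suppose that this fails for $J$, and work modulo the ideal $\mathfrak b=\{x:\ord x\ge1/2\}$. Then all the $a_P$ vanish, and the $\xi_{i,j}(a)$ with $i\notin J$ and $j\le2$ have a common value $v$. By \eqref{forms}, $\tau=(1-u)v$ and $p_i=v$ for $i\notin J$. In other words,
\begin{equation}\label{sparse}
a\equiv va_0^V\pmod{\mathfrak b}\quad\text{outside the coordinates in }J.
\end{equation}

\emph{Choice of $V$ and $a$.} Let $\nu(V)=\max_{v\in E}\ord(a^V-va_0^V)$, and let $a\in\OO^{N+1}$ be a primitive multiple of a vector attaining the maximum. Then $Ma=0$. By \eqref{aV}, removing $i$ from $V$ multiplies one coordinate of both $a^V$ and $a^V_0$ by $1-\zeta_i$, which has valuation $1$. Hence $\nu(V)\le\nu(\{1,\dots,k\})+1$ for every $V$. If $a$ is not spread, then \eqref{sparse} gives $\nu(V\setminus J)\ge\nu(V)+1/2$. Starting from $V=\{1,\dots,k\}$, we therefore reach a spread vector after at most two such removals.

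\emph{Choice of $b$.} Suppose that $\xi'(b)\in\mm$ for all basic ends, and work modulo $\mm$. Then all the $b_P$ vanish, and the $\eta_{i,j}(b)$ with $j\le2$ have a common value $v'$. By \eqref{forms}, all the $\eta_{i,j}(b)$ equal $v'$, and
\begin{equation}\label{trivialb}
b_P=0,\qquad b_i=e_{\alpha_{d_i}(P_i)}v',\qquad Ab_\infty=(u-q)v'.
\end{equation}
If $A$ is a unit, this confines $b$ to a line. If $A$ is not a unit, then $B$ is one, and the $\tau$-column of the equation $bM=0$ gives $b_\infty=0$. So a left kernel vector satisfying \eqref{trivialb} is again confined to a line. But the left kernel of $M$ in $\OO^{N+1}$ is saturated and has rank at least $2$. It therefore contains a vector $b$ for which some basic end $(\xi_0,\xi_0')$ has $\xi_0'(b)$ a unit.

\emph{A non-zero value.} As $a$ is spread, there are basic ends $(\xi_1,\xi_1')$ and $(\xi_2,\xi_2')$, with $\ord\xi_1(a)<1/2$ and $\ord\xi_2(a)<1/2$, such that the three supports are pairwise disjoint. Evaluate all forms at $a$ and $b$, and put $w_{ij}=\xi_i\xi_j'+\xi_j\xi_i'\in bWa$ for $i\neq j$. Since $\ell$ is odd,
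\begin{equation}\label{three}
\xi_2w_{01}+\xi_1w_{02}-\xi_0w_{12}=2\xi_0'\xi_1\xi_2\ne0\quad\text{in }\OO/\lambda.
\end{equation}
So $bWa\ne0$, which proves the lemma when $S=\ell$.

\emph{The case $S=\ell^2$.} Here $\OO/\lambda=\F_\ell+\F_\ell u$ is a field of order $\ell^2$ in which $u^2=q$. Every prime $P$ of the conductor has $q^{\deg P}\equiv1\pmod\ell$, so its degree is at least $2$. It suffices to find $x\ne0$ such that $x$ and $ux$ both lie in $bWa$.

Suppose first that $(a_P,b_P)\not\equiv(0,0)$ for some fixed $P$. Row $P$ of $Ma=0$, or column $P$ of $bM=0$, shows that the coefficient of $b_Pa_P$ in \eqref{diagonal} is integral. Thus $u^{\deg P}\equiv1$. The ends attached to the last two roots of $P$ are then $(qa_P,b_P)$ and $u(qa_P,b_P)$. The first of these has a non-zero pairing \eqref{generator}: with itself if $a_Pb_P\not\equiv0$, with $(\xi_0,\xi_0')$ if $b_P\equiv0$, and with $(\xi_1,\xi_1')$ if $a_P\equiv0$. This gives $x$ and $ux$.

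Otherwise all the $a_P$ and $b_P$ vanish modulo $\lambda$, and \eqref{three} gives a non-zero pairing $x$ of two basic ends of the second kind. Raise $j$ and $j'$ by one in one of these ends. By \eqref{forms}, this multiplies $\xi$ by $u$ and $\xi'$ by $q/u=u$, which gives $ux$.\qed

\subsection{Proof of Lemma \ref{step}}
We first record a consequence of the previous proof:
\begin{itemize}
\item[$(*)$] Given spaces of column vectors and of row vectors over $\OO/\mm$, each of dimension at least $6$, some generator of $W$ pairs them non-trivially.
\end{itemize}
To see this, extend scalars to the algebraic closure of $\OO/\mm$, and read ``$\ord<1/2$'' as ``non-zero''. By \eqref{sparse}, the vectors that are not spread lie in finitely many subspaces of dimension at most $5$. The solutions of \eqref{trivialb} lie in a plane. We can choose $a$ and $b$ outside these sets and apply \eqref{three}.

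We may assume that $M$ itself stalls at $m$. The numbers $\kappa=\kappa_{m-1}$ and $\kappa'=\kappa_m$ are the same for all the matrices $M+\lambda^mw$. Choose bases in which $M$ is in Smith normal form, and write $M=\mathrm{diag}(M_1,M_2)$, where the diagonal entries of $M_1$ have valuation less than $m$. Write $w$ in corresponding blocks. Then $M+\lambda^mw$ is equivalent to the direct sum of $M_1$ and
\begin{equation}\label{schur}
M_2+\lambda^mw_{22}-\lambda^{2m}w_{21}(M_1+\lambda^mw_{11})^{-1}w_{12}.
\end{equation}

\emph{Suppose that $\kappa\le30$.} Then stalling forces $\kappa_{m+1}=\kappa$. Take $M_2$ of size $\kappa$, so that $M_2\equiv0\pmod{\lambda^{m+1}}$ and the diagonal entries of $M_1$ have valuation less than $m-1$. Then \eqref{schur} is congruent to $\lambda^mw_{22}$ modulo $\lambda^{m+1}$. If $M+\lambda^mw$ stalls, it follows that $w_{22}\equiv0\pmod\lambda$. Let $a,b$ be the vectors given by the stalling of $M$. Their first blocks vanish modulo $\lambda$, so $bwa=0$. This confines $w$ to a subgroup of index at least $S$.

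\emph{Suppose that $\kappa>30$.} Take $M_2$ of size $\kappa'$, and note that $\kappa\ge\kappa'>\frac{29}{30}\kappa>29$. After division by $\lambda^m$, the matrix \eqref{schur} reduces to $\lambda^{-m}M_2+w_{22}$ modulo $\mm$. If $M+\lambda^mw$ stalls, this reduction has rank less than $\kappa/30$. So the difference of two stalling elements of $W$ has a lower right block of rank less than $\kappa/15<\kappa'/3$. It now suffices to find a subgroup of $W$ of order $\ell^2$ in which every non-zero element has $w_{22}$ of rank at least $\kappa'/3$ modulo $\mm$. Each of its cosets will contain at most one stalling element.

Suppose that $w_{22}$ has rank $j\le\kappa'-6$. By $(*)$, some generator $w'$ pairs its left and right kernels non-trivially. In suitable bases, a minor of size $j+1$ of $w_{22}+xw'_{22}$ is then a polynomial in $x$ with zero constant term and non-zero linear term. Its degree is at most $2$, since $w'$ has rank at most $2$. So it is non-zero at $x=1$ or at $x=-1$, and we can raise the rank by $1$ or $2$.

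Starting from $0$, we obtain in this way an element whose block has rank in $[\kappa'/3,\kappa'/3+2)$, and another whose block has rank at least $\kappa'-5$. Every non-trivial $\F_\ell$-combination of the two blocks has rank at least $\min\{\kappa'/3,\,2\kappa'/3-7\}=\kappa'/3$.\qed

\section{From boxes to the whole family}\label{counting}

\subsection{Counting characters}
For $1<\ell^j\le r$, let $o_j$ be the order of $q$ modulo $\ell^j$, and let $\theta_j=\varphi(\ell^j)/o_j$. Put $\Theta=\sum_j\theta_j$; the last term of this sum is $\theta$. A prime of degree $d$ is the conductor of $c_d=\sum_{j:\,o_j\mid d}\varphi(\ell^j)$ characters with $\chi^r=1$. The generating series of all primitive characters with $\chi^r=1$ is therefore
\[\prod_d(1+c_dx^d)^{\#\PP_d}=G(x)\prod_j\big(1-(qx)^{o_j}\big)^{-\theta_j},\]
where $G$ is holomorphic for $|x|<q^{-1/2}$ and $G(1/q)>0$. As a function of $(qx)^{o_1}$, this has a pole of order $\Theta$ at $1$, and its other poles on the unit circle have smaller order. The same computation for $r/\ell$ shows that the characters of smaller order are negligible. Hence $\#\FF_r(n)\asymp q^nn^{\Theta-1}$.

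We write $\Pr$ and $\EE$ for the uniform measure on $\FF_r(n)$. Removing one prime from the conductor and using $\Theta\ge1$, we get
\begin{equation}\label{onedegree}
\Pr(\text{the conductor has a prime factor of degree }d)\ll1/d.
\end{equation}
Let $N_0=(\log n)^2$, and let $\FF^*$ be the set of characters whose conductor has $N\le N_0$ prime factors. We have $\EE\,2^N\ll\prod_{d\le n}(1+2rq^{-d})^{\#\PP_d}\ll n^{2r}$, so the complement of $\FF^*$ has probability $O(1/n)$.

Call $d$ \emph{simple} for $\chi$ if exactly one prime of degree $d$ divides the conductor, and the component of $\chi$ at that prime has order $r$. Let $\omega_x(\chi)$ be the number of simple degrees that are at least $x$. For $Y\ge1$, put
\[k_Y(\chi)=\min_{h\ge0}\big(h+\omega_{2^{h+1}Y}(\chi)\big),\]
where $h$ runs over the integers. With $k=k_Y(\chi)$, the $k$ largest simple degrees $d_1<\dots<d_k$ satisfy $d_i\ge2^iY$, as we see by taking $h=i-1$. Varying the components at these degrees does not change the set of simple degrees. We thus obtain a partition of $\FF^*$ into boxes, on each of which the degrees of the prime factors are constant.

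\begin{lem}\label{weighted}
Let $0<\rho<1$ and $\delta=\delta(\rho)$. Then
\[\EE\big(\mathbf 1_{\FF^*}\,\rho^{k_Y(\chi)}\big)\ll(\log n)^3(Y/n)^\delta.\]
If we also require the conductor to have a prime factor of degree $d<n$, the bound may be multiplied by $n/(d(n-d))$.
\end{lem}

\begin{proof}
For $1\le n'\le n$, let $\Sigma(n',x)$ be the sum of $\rho^{\omega_x(\chi)}$ over the primitive $\chi$ with $\chi^r=1$ whose conductor has degree $n'$ and at most $N_0$ prime factors. Such a conductor has a prime factor of degree at least $n'/N_0$. Removing a prime changes $\omega_x$ by at most $1$. Therefore
\begin{align*}
\Sigma(n',x)&\ll\frac{N_0q^{n'}}{n'}\prod_{d\le n}\Big((1+c_dq^{-d})^{\#\PP_d}-\mathbf 1_{d\ge x,\ r\mid q^d-1}(1-\rho)\varphi(r)\frac{\#\PP_d}{q^d}\Big)\\
&\ll\frac{N_0q^{n'}}{n'}\,n^\Theta\min\{1,x/n\}^{\theta(1-\rho)}.
\end{align*}
Now $\rho^{k_Y}\le\sum_h\rho^h\rho^{\omega_{2^{h+1}Y}}$. Since $\delta\le\theta(1-\rho)$ and $2^\delta\rho\le1$, we have
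\[\sum_{h\ge0}\rho^h\min\{1,2^{h+1}Y/n\}^{\theta(1-\rho)}\ll(Y/n)^\delta\log n.\]
The first claim follows by taking $n'=n$. For the second, remove the prime of degree $d$, for whose component there are $O(q^d/d)$ choices, and take $n'=n-d$.
\end{proof}

\subsection{Proof of Theorem \ref{general}}
When $D$ is large, Theorem \ref{box} can use fewer primes. This loss is made up by a divisibility condition on the degrees.

Let $o$ be the multiplicative order of $q^s$ modulo $\mm$. The minimal polynomial of $q^s$ over $\Q_\ell(\zeta)$ has degree $D/\varphi(r)$, and it reduces to a power of an irreducible polynomial of degree at most $o$. The reduction of $q^s$ is a root of $X^d-1$ only if $o\mid d$, and its multiplicity is then the $\ell$-part of $d$. Let $d_0=o\ell^j$, where $j\ge0$ is least with $d_0\ge D/(\varphi(r)N_0)$. By \eqref{congruence}, if $\chi\in\FF^*$ and $L(s,\chi)=0$, then the conductor has a prime factor whose degree $d$ is a multiple of $d_0$.

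The largest multiple of $d_0$ up to $n$ exceeds $n/2$, so it contributes $O(1/n)$ by \eqref{onedegree}. Over the other multiples, the sum of $n/(d(n-d))$ is $O(\log n/d_0)$. Take $S^{-1/2}<\rho<1$ and $Y=D(\log n)^7$. Theorem \ref{box} and Lemma \ref{weighted} give
\[\Pr\big(L(s,\chi)=0\big)\ll\frac1n+\frac{(\log n)^{O(1)}}{d_0}\Big(\frac Dn\Big)^{\delta(\rho)}\ll(\log n)^{O(1)}n^{-\delta(\rho)},\]
because $D\ll N_0d_0$ and $\delta(\rho)\le1$. It remains to take $\rho$ close to $S^{-1/2}$.\qed

\subsection{Proof of Corollary \ref{many}}
(i) Put $x=n^{\delta/4}$. By \eqref{congruence}, the order $o$ attached to a common zero divides the degree of a prime factor of each conductor. By \eqref{onedegree}, the probability that some $o>x$ does this is $\ll\sum_{o>x}(\log n/o)^2\ll(\log n)^2/x$. Also, outside a set of probability $O(\log n/x)$, we have $\chi'\in\FF^*$ and the degrees of the prime factors of its conductor have $\ell$-part at most $x$. For such $\chi'$, \eqref{congruence} shows that at most $N_0x^3$ inverse roots of $\mathcal L(X,\chi')$ have $o\le x$. Applying Theorem \ref{general} to $\chi$ at each of them gives the bound $O(N_0x^3n^{-\delta+\varepsilon})$, as required.

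(ii) For a zero on the critical line, $q^s$ is an algebraic integer whose conjugates all have modulus $\sqrt q$. Bounding the coefficients of the minimal polynomial shows that there are $\exp(O(h^2))$ such numbers of degree at most $h$. Take $h$ to be a small multiple of $\sqrt{\log n}$ and sum the bound of Theorem \ref{general}.

(iii) Implied constants may now depend on $s$. Let $C_1$ be large, and let $\mathrm{ex}(d)$ be the exponent of $(\Z/d\Z)^\times$. We claim that, with probability $1-o(1)$, the degree $d$ of every prime factor of the conductor has the following properties: it has at most $(\log n)^3$ divisors, its $\ell$-part is at most $(\log n)^2$, and $\mathrm{ex}(d)\le n(\log n)^{-C_1}$. The first two follow at once from \eqref{onedegree}.

The third is a weak form of the normal order of Carmichael's function \cite{EPS}. We include the argument because we need a bound for the exceptional set. For a rational prime $p$, let $\nu_p(d)$ count the primes dividing $d$ that are $1$ modulo $p$. For multiplicative $f$ with $0\le f\le1$, we have $\sum_{d\le x}f(d)\ll\frac x{\log x}\sum_{d\le x}f(d)/d$ by \cite[Theorem 01]{HT}. Hence $\sum_{d\le x}2^{-\nu_p(d)}\ll_px(\log x)^{-1/(2p-2)}$. For fixed $p_0$, it follows that all but $O(x(\log x)^{-c})$ integers $d\le x$ satisfy $\nu_p(d)\ge\log\log x/(2p-2)$ for every $p\le p_0$, where $c=c(p_0)>0$. If $p_0$ is large enough, these integers satisfy
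\[\mathrm{ex}(d)\le d\prod_{p\le p_0}p^{1-\nu_p(d)}\ll x(\log x)^{-C_1-1}.\]
The claim follows by summing \eqref{onedegree} over the exceptions in the $O(\log\log n)$ dyadic ranges with $d>n(\log n)^{-C_1}$.

Let $\chi\in\FF^*$ have these properties. Suppose that $\zeta'q^s$ is an inverse root of $\mathcal L(X,\chi)$, where $\zeta'$ is a root of unity of order $f\ell^j$ with $\ell\nmid f$. By \eqref{congruence}, $f$ divides $od$ for one of the degrees $d$, where $o$ is the order of $q^s$ modulo $\mm$. Moreover, $\zeta'q^s$ has $\gg\ell^j$ conjugates over $E(\mu_f)$, all with the same reduction. So \eqref{congruence} also gives $\ell^j\ll(\log n)^4$.

The roots of unity of a given order form $O(1)$ conjugacy classes over $\Q(\zeta,q^s)$, and vanishing depends only on the class. Hence on each box there are only $(\log n)^{O(1)}$ points to test. Each of them has $D\ll\ell^j\,\mathrm{ex}(od)\ll n(\log n)^{4-C_1}$. Apply Theorem \ref{box} and Lemma \ref{weighted} with $Y=n(\log n)^{12-C_1}$ and a fixed $\rho\in(\ell^{-1/2},1)$. The probability of a zero at one of these points is $\ll(\log n)^{O(1)-C_1\delta(\rho)}$, where the $O(1)$ in the exponent does not depend on $C_1$. This tends to zero when $C_1$ is large.\qed

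\end{document}
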